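\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\ann}{\operatorname{ann}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title{Noetherian domains that are bounded on one side}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16P40, 16P50, 16P60, 16K40}
\keywords{Fully bounded noetherian ring, second layer condition, critical density, free field}

\begin{document}

\begin{abstract}
Full boundedness and the second layer condition are the two standard hypotheses under which the modules over a noetherian ring are controlled by its prime ideals. We show that neither is left-right symmetric. There is a left and right noetherian domain which is left fully bounded but not right bounded, and there is one which satisfies the second layer condition on the right but not on the left. Both are rings of infinite matrices over a noncommutative discrete valuation ring, in which each nonzero element is a unit in all but finitely many diagonal blocks.
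\end{abstract}

\maketitle

\section{Introduction}

A nonzero one-sided ideal of a noetherian domain satisfying a polynomial identity always contains a nonzero two-sided ideal. Much of the module theory of such rings rests on this fact alone. A prime ring is called \emph{right bounded} if each essential right ideal contains a nonzero ideal, and a right noetherian ring is \emph{right fully bounded}, or \emph{right FBN}, if all of its prime factor rings are right bounded. The right FBN rings are exactly the right noetherian rings whose indecomposable injective right modules correspond bijectively to their prime ideals \cite[Chapter 9]{GW}.

In this paper, \emph{noetherian} means left and right noetherian. It is an old question whether a noetherian ring which is fully bounded on one side must be fully bounded on the other. Our first theorem shows that this fails, even for domains.

\begin{theorem}[Theorem~\ref{thm:FBN}]
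\label{thm:FBN-intro}
Let $k$ be a countably infinite field. There is a noetherian domain $R$, which is a $k$-algebra, such that
\begin{enumerate}
\item $R$ is left FBN, of left Krull dimension $1$;
\item $R$ is not right bounded, and has right Krull dimension $2$.
\end{enumerate}
\end{theorem}

Jategaonkar's \emph{second layer condition} is the weakening of full boundedness on which localization theory for noetherian rings is built \cite{Ja2}, \cite[Chapter 12]{GW}; we recall the definition in Section~\ref{sec:SLC}. It holds for FBN rings, for enveloping algebras of finite-dimensional solvable Lie algebras, and for group algebras of polycyclic-by-finite groups. It also has a left and a right version, and the same question arises. The answer is again negative.

\begin{theorem}[Theorem~\ref{thm:SLC}]
\label{thm:SLC-intro}
Let $k$ be a countably infinite field. There is a noetherian domain $R$, which is a $k$-algebra with exactly one nonzero prime ideal, such that $R$ satisfies the right strong second layer condition but not the left second layer condition.
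\end{theorem}

To our knowledge, neither question had been answered before. Boundedness is known to be symmetric for hereditary noetherian prime rings \cite{Le}. The classical failure of the second layer condition, for $U(\mathfrak{sl}_2(\mb{C}))$, occurs on both sides, since that algebra is isomorphic to its opposite. The basic structure theorems for FBN rings are due to Jategaonkar \cite{Ja1}, who assumed the condition on both sides, and to Cauchon \cite{Ca}, who assumed it on one. Theorem~\ref{thm:FBN-intro} shows that these settings really differ: the two Krull dimensions of a two-sided FBN ring agree \cite{Ja1}, and this does not extend to the one-sided case. For another symmetry question about noetherian rings, that of finite self-injective dimension, see the recent work of Shaul \cite{Sh}.

Our construction uses an analog of a density condition from the work of Bell and Rogalski on $\mb{Z}$-graded simple rings \cite{BR}. They define subrings of a skew Laurent ring by imposing local conditions along the orbit of a closed subset. If the orbit is \emph{critically dense}, so that each nonzero function is a unit along all but finitely many of its members, then a given one-sided ideal interacts with only finitely many of these conditions, and the ring is noetherian \cite[Proposition 2.18]{BR}. That argument in turn goes back to \cite{KRS}.

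To see what this has to do with boundedness, let $C$ be a Dedekind domain with an automorphism $\sigma$, and let $\mathfrak{p}$ be a maximal ideal with infinite orbit. The ring $C[t;\sigma]$ acts along the forward half of the orbit by infinite upper triangular matrices over $C_{\mathfrak p}$, with
\[
c \mapsto \operatorname{diag}(c, \sigma(c), \sigma^2(c), \dots), \qquad t \mapsto \textstyle\sum_{i \geq 0} e_{i,i+1}.
\]
Modulo $\mathfrak p$, a row of these matrices is a module spread over infinitely many points, and the density of the orbit makes it faithful. A column involves only finitely many points, and is unfaithful. The ring $C[t;\sigma]$ does not inherit this asymmetry, since it has many modules not seen by these matrices. We construct instead a ring of upper triangular matrices in which critical density holds for \emph{every} nonzero element, and whose one-sided ideals are all detected by the matrices. For this, we use Cohn's free field, whose generators can be placed one at a time. The inductive scheme, in which generic solutions of linear equations are adjoined until a prescribed overring controls all ideals, is modeled on Heitmann's construction of commutative rings with a given completion \cite{He}. Off-diagonal matrix entries behave like derivations, and in this respect our rings resemble those of Goodearl and Lenagan \cite{GL}.

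We leave some questions open. Our rings are countable, and they are not finitely generated as algebras. Can Theorems~\ref{thm:FBN-intro} and \ref{thm:SLC-intro} be realized by finitely generated algebras, or by algebras of finite Gelfand-Kirillov dimension? Is there a semilocal noetherian ring which is fully bounded on only one side?

\section{Some rings of infinite matrices}
\label{sec:matrices}

\emph{From now on, $k$ is a countably infinite field.} Let $D$ be the free field over $k$ on two generators $a, b$. Its definition is recalled in Section~\ref{sec:free}; for now it matters only that $D$ is a countable division $k$-algebra. Let $s$ be a central indeterminate, and put
\[
\mc{O} = D[[s]], \qquad K = D((s)).
\]
We consider matrices with rows and columns indexed by $\mb{N} = \{0, 1, 2, \dots\}$. The matrix units are written $e_{ij}$, and $\eps_n = e_{00} + \dots + e_{n-1,n-1}$ for $n \geq 1$. A matrix or vector is \emph{finitely supported} if it has finitely many nonzero entries.

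In this section we define the two overrings which will control our examples, and work out their basic properties. Each is a directed union of subrings of block upper triangular matrices, which we call its \emph{levels}.

\begin{definition}
\label{def:T}
The letter $T$ denotes one of the following two rings.
\begin{enumerate}
\item[(A)] $T$ is the ring of all upper triangular matrices over $\mc{O}$. It has one level, namely $T$ itself, and the \emph{blocks} of this level are the one-element subsets of $\mb{N}$.
\item[(B)] For $m \geq 0$, partition $\mb{N}$ into the \emph{blocks} $\{0\}$ and $\{(l-1)2^m + 1, \dots, l2^m\}$ for $l \geq 1$. Let $T^{(m)}$ be the ring of matrices over $\mc{O}$ whose nonzero entries all lie in the diagonal blocks, apart from finitely many in row $0$. Then $T = \bigcup_m T^{(m)}$, and the levels are the $T^{(m)}$.
\end{enumerate}
\end{definition}

We identify $\mc{O}$ with the scalar matrices in $T$. Then $s$ is a central nonzerodivisor, and $s^N T$ consists of the matrices in $T$ with all entries in $s^N \mc{O}$. Every finite subset of $T$ lies in a level.

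Let $S$ be a level, and number its blocks $j = 0, 1, 2, \dots$ in order. Extracting the $j$th diagonal block is a ring homomorphism $\pi_j : S \to \Lambda_j$, where $\Lambda_j$ is a full matrix ring over $\mc{O}$. Conversely, every block diagonal matrix over $\mc{O}$ belongs to $S$. We call $n \geq 1$ a \emph{cut} of $S$ if $\{0, \dots, n-1\}$ is a union of blocks. In that case $(1 - \eps_n) S \eps_n = 0$.

\begin{definition}
A square matrix $C \in M_r(T)$ is \emph{admissible} if, for a level $S$ containing its entries, $\pi_j(C)$ is invertible over $K$ for all $j$, and invertible over $\mc{O}$ for all but finitely many $j$. An element $q \in T[s^{-1}]$ is \emph{finitely polar} if $(1 - \eps_n) q \in T$ for some $n$, and hence for all larger $n$.
\end{definition}

Admissibility does not depend on the choice of $S$, because passing to a higher level replaces the matrices $\pi_j(C)$ by direct sums of finitely many of them.

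\begin{lemma}
\label{lem:inverse}
An admissible matrix $C \in M_r(T)$ is invertible in $M_r(T[s^{-1}])$, and the entries of its inverse are finitely polar.
\end{lemma}
\begin{proof}
Take a level $S$ containing the entries of $C$, and a cut $n$ beyond which all $\pi_j(C)$ are invertible over $\mc{O}$. With respect to the idempotents $\eps = \eps_n$ and $1 - \eps$ we have
\[
C = \begin{pmatrix} \alpha & \beta \\ 0 & \gamma \end{pmatrix}.
\]
The matrix $\alpha$ is block triangular of finite size, with diagonal blocks invertible over $K$. So it is invertible over $\eps S \eps [s^{-1}]$. The matrix $\gamma$ is invertible over $(1-\eps)S(1-\eps)$. Indeed, in case (A) it is upper triangular with invertible diagonal entries in $M_r(\mc{O})$, and can be inverted by back substitution; in case (B) it is block diagonal. Thus
\[
C^{-1} = \begin{pmatrix} \alpha^{-1} & -\alpha^{-1}\beta\gamma^{-1} \\ 0 & \gamma^{-1} \end{pmatrix},
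\]
and $(1-\eps)C^{-1} = \gamma^{-1}$ has entries in $T$.
\end{proof}

Next we describe the modules formed by the rows and the columns of $T$.

\begin{lemma}
\label{lem:rows}
\begin{enumerate}
\item In case (A), the nonzero submodules of the right module $e_{ii}T/se_{ii}T$ are the modules $W_j$ for $j \geq i$, where $W_j$ consists of all rows over $D$ that vanish in the positions less than $j$.
\item In case (B), the finitely supported rows over $D$ indexed by $\{1, 2, \dots\}$ form a simple right module $V$, and $e_{ii}T/se_{ii}T \cong V$ for $i \geq 1$. The module $e_{00}T/se_{00}T$ contains $V$ with simple quotient $D$.
\item In case (B), for $i \geq 1$ the left module $Te_{ii}/sTe_{ii}$ is isomorphic to the module $M$ of finitely supported columns over $D$ indexed by $\mb{N}$. The only submodule of $M$ other than $0$ and $M$ is the set $U$ of columns supported in position $0$.
\item In both cases, for all $n, N \geq 1$, the right module $\eps_n T/s^N \eps_n T$ is noetherian of Krull dimension at most $1$, and the left module $T\eps_n/s^N T\eps_n$ has finite length.
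\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that the first nonzero entry of a row $w$ is in position $j$. Then $w \in W_j$, and $wT \supseteq w e_{jj} T = W_j$.

(2) and (3). In case (B) each row and each column of an element of $T$ is finitely supported, and column $0$ is supported in position $0$. Moreover, $T$ contains every finitely supported matrix over $\mc{O}$ whose entries in the positions $(i,0)$, $i \geq 1$, are zero. Both statements follow by applying these matrices to a given vector.

(4) Filtering by powers of $s$ reduces us to the modules $e_{ii}T/se_{ii}T$ and $Te_{ii}/sTe_{ii}$. These are covered by (1)--(3), except for $Te_{ii}/sTe_{ii}$ in case (A) and $Te_{00}/sTe_{00}$ in case (B), which are finite-dimensional over $D$.
\end{proof}

The last two results of this section concern the denominators of finitely polar elements.

\begin{lemma}
\label{lem:denom}
If $q$ is finitely polar, then there are admissible elements $u, u' \in T$ with $qu \in T$ and $u'q \in T$.
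\end{lemma}
\begin{proof}
Write $q = q_0 + s^{-N} w$ with $q_0 \in T$, $N \geq 1$ and $w \in \eps_n T$. We may take $u' = s^N \eps_n + (1 - \eps_n)$.

It remains to find an admissible $u$ with $wu \in s^N T$. In case (B), $w$ is finitely supported, so $w = w\eps_l$ for some $l$, and we take $u = s^N \eps_l + (1 - \eps_l)$.

In case (A), let $\bar w$ be the image of $w$ in $\eps_n T/s^N \eps_n T$. This module is noetherian, so the chain $\bar w \eps_1 T \subseteq \bar w \eps_2 T \subseteq \cdots$ stabilizes, say at $\bar w \eps_l T$. For each $j \geq l$ we can then write $\bar w e_{jj} = \bar w t_j$ with $t_j \in \eps_l T e_{jj}$. Let $t = \sum_{j \geq l} t_j$, which is the upper triangular matrix whose $j$th column is that of $t_j$ for $j \geq l$, and is zero for $j < l$. Comparing columns gives $\bar w t = \bar w (1 - \eps_l)$. Hence
\[
u = s^N \eps_l + (1 - \eps_l) - t
\]
satisfies $\bar w u = 0$. Since $t$ is strictly upper triangular, $u$ is admissible.
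\end{proof}

\begin{lemma}
\label{lem:cyclic}
Let $c \in T$ have a finitely polar inverse in $T[s^{-1}]$. Then there are $n, N \geq 1$ such that
\begin{enumerate}
\item $T/cT$ is isomorphic to a submodule of $\eps_n T/s^N \eps_n T$;
\item $T/Tc$ is a homomorphic image of $T\eps_n/s^N T\eps_n$;
\item $e_{jj} \in Tc$ for all $j \geq n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $c^{-1} = q_0 + s^{-N} w$ with $q_0 \in T$ and $w \in \eps_n T$. Then
\[
T/cT \cong c^{-1}T/T = (s^{-N} wT + T)/T \cong wT/(wT \cap s^N T),
\]
which proves (1). Similarly, $T/Tc \cong (s^{-N} Tw + T)/T$. As $w = \eps_n w$, the map $t \mapsto s^{-N} t w + T$ sends $T\eps_n$ onto this module, and it kills $s^N T \eps_n$. This proves (2). Finally, for $j \geq n$ we have $e_{jj} = (e_{jj} c^{-1}) c = e_{jj} q_0 c$.
\end{proof}

\section{Critically dense embeddings of free fields}
\label{sec:free}

In this section we construct a noetherian domain inside $T$. The argument treats cases (A) and (B) together.

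We first recall what we need about free fields. An $r \times r$ matrix over the free algebra $k\langle X \rangle$ is \emph{full} if it is not the product of an $r \times (r-1)$ matrix and an $(r-1) \times r$ matrix. The algebra $k \langle X \rangle$ is contained in a division ring $\mc{F}(X)$, the \emph{free field}, and the following statements hold.
\begin{enumerate}
\item[(F1)] A square matrix over $k\langle X \rangle$ is invertible over $\mc{F}(X)$ if and only if it is full. Every element of $\mc{F}(X)$ is an entry of the inverse of a full matrix.
\item[(F2)] A $k$-algebra homomorphism from $k \langle X \rangle$ which makes all full matrices invertible extends uniquely to $\mc{F}(X)$.
\item[(F3)] As $k$ is infinite, a square matrix over $k\langle X \rangle$ is full if and only if, for some $n$, it becomes invertible under some substitution of elements of $M_n(k)$ for the variables.
\end{enumerate}
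For (F1) and (F2), see \cite[Chapter 7]{Co2}. Statement (F3) is a standard form of the specialization lemma of Amitsur and Cohn; see \cite{Am} and \cite[Section 6.2]{Co1}, and also \cite{IQS} for linear matrices, to which the general case reduces by linearization. By (F1), a direct sum of full matrices is full.

\begin{lemma}
\label{lem:special}
Let $X$ be a finite set with at least two elements, and let $A(X,y)$ be a full matrix over $k\langle X, y \rangle$. Then there is $p \in k\langle X \rangle$ such that $A(X,p)$ is full over $k\langle X \rangle$.
\end{lemma}
\begin{proof}
By (F3), for some $n$ the substitutions $(\xi, \eta) \in M_n(k)^X \times M_n(k)$ with $A(\xi, \eta)$ invertible form a nonempty Zariski open set. The substitutions for which $\xi$ generates the algebra $M_n(k)$ form another, since $M_n(k)$ is generated by two elements. As $k$ is infinite, some $(\xi, \eta)$ lies in both sets. Write $\eta = p(\xi)$. Then $A(X,p)$ is invertible at $\xi$, so it is full.
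\end{proof}

The next definition is our substitute for the critical density of an orbit.

\begin{definition}
A $k$-algebra homomorphism $\rho: k\langle X \rangle \to T$ is \emph{critically dense} if $\rho(A)$ is admissible for every full matrix $A$ over $k \langle X \rangle$.
\end{definition}

By Lemma~\ref{lem:inverse}, (F1) and (F2), such a $\rho$ extends to an embedding of $\mc{F}(X)$ in $T[s^{-1}]$. Its image $Q_\rho$ is a division ring, and every element of $Q_\rho$ is finitely polar. For example, the map $k\langle a, b \rangle \subseteq D \subseteq T$ is critically dense.

The main technical step is to show that a new variable can be added while prescribing its value up to multiples of an admissible element.

\begin{proposition}
\label{prop:extend}
Let $X$ be a finite set with at least two elements, and let $\rho: k\langle X \rangle \to T$ be critically dense. Let $x, u \in T$ with $u$ admissible, and let $S$ be a level containing $\rho(X)$, $x$ and $u$. Then there is a block diagonal matrix $z \in S$ such that the extension of $\rho$ to $k\langle X, y \rangle$ given by $y \mapsto x + uz$ is critically dense. The same holds with $x + zu$ in place of $x + uz$.
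\end{proposition}
\begin{proof}
Put $\rho_j = \pi_j \circ \rho$. For a matrix $A$ over $k\langle X, y \rangle$ and $\eta \in \Lambda_j$, let $A[j, \eta]$ be the matrix over $\Lambda_j$ obtained by applying $\rho_j$ to $X$ and substituting $\eta$ for $y$.

List the countably many full matrices over $k\langle X, y \rangle$, and let $A_i$ be the direct sum of the first $i$ of them. By Lemma~\ref{lem:special}, choose $p_i \in k \langle X \rangle$ with $A_i(X, p_i)$ full. Since $\rho$ is critically dense, for each $i$ the matrix $A_i[j, \rho_j(p_i)]$ is invertible over $K$ for all $j$, and over $\mc{O}$ for almost all $j$. Let $i(j)$ be the largest $i \leq j$ for which it is invertible over $\mc{O}$; if there is none, put $i(j) = 0$ and $p_0 = 0$. Then $i(j) \to \infty$ as $j \to \infty$.

Give $\Lambda_j$ its $s$-adic metric, in which it is complete. We claim that for all $i$ and $j$ the set
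\[
\Omega_{ij} = \{ \eta \in \Lambda_j \mid A_i[j, \eta] \text{ is invertible over } K \}
\]
is open and dense. It is open because $\mathrm{GL}_d(K)$ is open in $M_d(K)$ for every $d$. For density, fix $\eta \in \Lambda_j$, let $\lambda$ be a central indeterminate, and consider
\[
B(\lambda) = A_i[\,j,\ \eta + \lambda(\rho_j(p_i) - \eta)\,],
\]
a square matrix over $K[\lambda]$. Elementary row and column operations over $K[\lambda]$ bring it to diagonal form. The diagonal entries are nonzero because $B(1)$ is invertible. A nonzero polynomial over $K$ has only finitely many central roots, so $B(s^N)$ is invertible for all large $N$. Thus $\eta + s^N(\rho_j(p_i) - \eta) \in \Omega_{ij}$ for all large $N$, and the claim follows.

Now define a ball $\mc{B}_j \subseteq \Lambda_j$ for each $j$. If $\pi_j(u)$ is a unit of $\Lambda_j$, let $\mc{B}_j = \rho_j(p_{i(j)}) + s\Lambda_j$. Otherwise choose $N$ with $s^N \pi_j(u)^{-1} \in \Lambda_j$, and let $\mc{B}_j = \pi_j(x) + s^N \Lambda_j$. In either case
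\begin{equation}
\label{eq:ball}
\mc{B}_j \subseteq \big(\pi_j(x) + \pi_j(u) \Lambda_j\big) \cap \big(\pi_j(x) + \Lambda_j \pi_j(u)\big).
\end{equation}
By the Baire category theorem there is $\eta_j \in \mc{B}_j \cap \bigcap_i \Omega_{ij}$. Write $\eta_j = \pi_j(x) + \pi_j(u) z_j$ with $z_j \in \Lambda_j$, and let $z$ be the block diagonal matrix with blocks $z_j$. Then $x + uz \in S$ and $\pi_j(x + uz) = \eta_j$ for all $j$.

Fix $i$. By construction $A_i[j, \eta_j]$ is invertible over $K$ for every $j$. For almost all $j$, the element $\pi_j(u)$ is a unit and $i(j) \geq i$. For these $j$ we have
\[
A_{i(j)}[j, \eta_j] \equiv A_{i(j)}[j, \rho_j(p_{i(j)})] \pmod{s},
\]
so $A_{i(j)}[j, \eta_j]$ is invertible over $\mc{O}$, and hence so is its direct summand $A_i[j, \eta_j]$. Therefore the image of each $A_i$ is admissible, and so is the image of each full matrix. The statement for $x + zu$ follows in the same way from \eqref{eq:ball}.
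\end{proof}

We can now carry out the construction.

\begin{proposition}
\label{prop:R}
There is a subring $R$ of $T$, containing $D$, with the following properties.
\begin{enumerate}
\item Every nonzero element of $R$ has a finitely polar inverse in $T[s^{-1}]$. In particular, $R$ is a domain.
\item For each finitely supported $x \in T$ with entries in $D$, and each $n \geq 1$, there is a nonzero $y \in R$ such that $\eps_n(y - x) \in sT$ and $(y - x)\eps_n \in sT$.
\item $IT \cap R = I$ for every finitely generated right ideal $I$ of $R$, and $TL \cap R = L$ for every finitely generated left ideal $L$ of $R$.
\end{enumerate}
\end{proposition}
\begin{proof}
We build finite sets $\{a, b\} = X_0 \subseteq X_1 \subseteq \cdots$ and compatible critically dense homomorphisms $\rho^{(l)}: k\langle X_l \rangle \to T$, starting from $k \langle a, b \rangle \subseteq D \subseteq T$. Write $Q_l = Q_{\rho^{(l)}}$ and $R_l = Q_l \cap T$. These rings are countable, and they increase with $l$ by the uniqueness in (F2). At each stage we add finitely many variables, in order to perform one task of the following three kinds.

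\emph{Approximation.} Let $x$ and $n$ be as in (2). Choose a level $S$ containing $x$ and $\rho^{(l)}(X_l)$, and a cut $n' \geq n$ of $S$. Apply Proposition~\ref{prop:extend} with $u = s\eps_{n'} + (1 - \eps_{n'})$. The image $y = x + uz$ of the new variable lies in $R_{l+1}$, and it is nonzero because the free field embeds. Since $z$ is block diagonal, it commutes with $\eps_{n'}$. So $\eps_{n'}(y - x) = (y - x)\eps_{n'} = s\eps_{n'} z$, and $y$ is as required in (2).

\emph{Right equations.} Let $a_1, \dots, a_r, v \in R_l$ with $a_1 \neq 0$, and suppose that $v = \sum_i a_i x_i$ for some $x_i \in T$. For $i \geq 2$ the element $a_1^{-1} a_i \in Q_l$ is finitely polar, so by Lemma~\ref{lem:denom} there is an admissible $u_i$ with $a_1^{-1} a_i u_i \in T$. Applying Proposition~\ref{prop:extend} $r - 1$ times, we add variables with images $y_i = x_i + u_i z_i$, for $2 \leq i \leq r$. The element
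\[
y_1 = a_1^{-1}\Big(v - \sum_{i \geq 2} a_i y_i\Big) = x_1 - \sum_{i \geq 2} (a_1^{-1} a_i u_i) z_i
\]
lies in $Q_{l+1}$ by the first expression, and in $T$ by the second. Thus $v = \sum_i a_i y_i$ with all $y_i \in R_{l+1}$.

\emph{Left equations.} Suppose instead that $v = \sum_i x_i a_i$. Choose admissible $u_i'$ with $u_i' a_i a_1^{-1} \in T$, and add variables with images $y_i = x_i + z_i u_i'$ for $i \geq 2$. Then $y_1 = (v - \sum_{i \geq 2} y_i a_i) a_1^{-1}$ lies in $R_{l+1}$, and $v = \sum_i y_i a_i$.

There are countably many approximation tasks, and each $R_l$ gives rise to countably many equations $(a_1, \dots, a_r, v)$. So we can order the tasks in such a way that each is performed at some stage. Let $R = \bigcup_l R_l$. The inverse of a nonzero element of $R_l$ lies in $Q_l$, which gives (1). Properties (2) and (3) hold by construction.
\end{proof}

\begin{proposition}
\label{prop:noeth}
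The ring $R$ of Proposition~\ref{prop:R} is noetherian. For $0 \neq c \in R$, the natural maps $R/cR \to T/cT$ and $R/Rc \to T/Tc$ are injective. Moreover, $R/cR$ has Krull dimension at most $1$, and $R/Rc$ has finite length.
\end{proposition}
\begin{proof}
Fix $0 \neq c \in R$. By Lemmas~\ref{lem:cyclic} and \ref{lem:rows}(4), the $T$-module $T/cT$ is noetherian of Krull dimension at most $1$, and $T/Tc$ has finite length.

By Proposition~\ref{prop:R}(3), the map $I \mapsto IT/cT$ is a strictly increasing map from the finitely generated right ideals of $R$ containing $c$ to the submodules of $T/cT$. So these right ideals satisfy the ascending chain condition. As $c$ is arbitrary, $R$ is right noetherian. The same map now embeds the whole poset of submodules of $R/cR$ in that of $T/cT$, which gives the bound on Krull dimension. Injectivity of $R/cR \to T/cT$ is the equation $cT \cap R = cR$. The argument on the left is identical.
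\end{proof}

\section{Boundedness on one side}
\label{sec:FBN}

We are now in a position to prove Theorem~\ref{thm:FBN-intro}.

\begin{theorem}
\label{thm:FBN}
Let $T$ be as in case (A), and let $R \subseteq T$ be the noetherian domain given by Proposition~\ref{prop:R}.
\begin{enumerate}
\item $R$ is left FBN, of left Krull dimension $1$.
\item $R$ is not right bounded, and has right Krull dimension $2$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Let $0 \neq c \in R$, and take $n$ and $N$ as in Lemma~\ref{lem:cyclic}. By Proposition~\ref{prop:R}(2) with $x = 0$, there is a nonzero $y \in R$ with $y\eps_n \in sT$. Since $T$ is upper triangular, $T\eps_n = \eps_n T \eps_n$. Hence
\[
y\, T\eps_n = (y\eps_n) T \eps_n \subseteq sT\eps_n,
\]
and $y^N$ annihilates $T\eps_n/s^N T\eps_n$. It therefore annihilates the homomorphic image $T/Tc$, and its $R$-submodule $R/Rc$. So the annihilator of $R/Rc$ is a nonzero ideal contained in $Rc$. This proves that $R$ is left bounded.

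By Proposition~\ref{prop:noeth}, each proper factor ring of $R$ is left artinian. The proper prime factor rings are thus simple artinian, and so bounded. Hence $R$ is left FBN, of left Krull dimension at most $1$. It is not a division ring, because a nonzero $y$ with $y \eps_1 \in sT$ is not a unit of $T$. So its left Krull dimension is exactly $1$.

(2) Consider the right ideal
\[
J = \{ r \in R \mid e_{00} r \in sT \}.
\]
It is nonzero by Proposition~\ref{prop:R}(2), and hence essential, since $R$ is a noetherian domain. The same result gives, for each $j \geq 0$, an element $y_j \in R$ with $e_{00} y_j \equiv e_{0j} \pmod{sT}$.

Suppose that $r$ belongs to an ideal of $R$ contained in $J$. Then $y_j r \in J$, so
\[
e_{0j} r \equiv e_{00} y_j r \equiv 0 \pmod{sT} \quad \text{for all } j.
\]
Thus every row of $r$ is divisible by $s$, that is, $r \in sT$. If $r$ were nonzero, Lemma~\ref{lem:cyclic}(3) would give $e_{jj} \in Tr \subseteq sT$ for large $j$, which is false. So $J$ contains no nonzero ideal, and $R$ is not right bounded.

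Finally, $R/J$ embeds in $e_{00}T/se_{00}T$. In the notation of Lemma~\ref{lem:rows}(1), the image of $y_j$ lies in $W_j$ but not in $W_{j+1}$. So the submodules $(R/J) \cap W_j$ form a strictly descending chain, and $R/J$ is not artinian. By Proposition~\ref{prop:noeth}, every proper cyclic right module has Krull dimension at most $1$. The right Krull dimension of a noetherian domain which is not a division ring is the supremum of the ordinals $\operatorname{Kdim}(R/I) + 1$ over its nonzero right ideals $I$ \cite[Section 6.3]{MR}. It is therefore $2$.
\end{proof}

The opposite ring $R^{\mathrm{op}}$ is, of course, a noetherian domain which is right FBN but not left FBN.

\section{The second layer condition}
\label{sec:SLC}

We use the following description of the second layer condition, for which see \cite[Chapter 12]{GW}. Let $P$ be a prime ideal of a noetherian ring $R$. Call a finitely generated uniform right $R$-module $M$ \emph{undesirable for $P$} if there is a prime $P' \subsetneq P$ with $MP' = 0$ such that
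\begin{enumerate}
\item[(i)] $U = \ann_M(P)$ is nonzero, and all of its nonzero submodules have annihilator $P$;
\item[(ii)] $M/U$ is nonzero and uniform, and all of its nonzero submodules have annihilator $P'$.
\end{enumerate}
The ring $R$ satisfies the \emph{right strong second layer condition} if no prime has an undesirable module. It satisfies the \emph{right second layer condition} if no prime $P$ has an undesirable module for which $U$ is torsionfree over $R/P$. The left-hand conditions are defined symmetrically.

For the rest of the paper, $T$ is as in case (B) and $R \subseteq T$ is the noetherian domain given by Proposition~\ref{prop:R}. Sending a matrix to its $(0,0)$-entry modulo $s$ is a ring homomorphism $R \to D$, which is onto since $D \subseteq R$. Its kernel
\[
P = \{ r \in R \mid r_{00} \in s\mc{O} \}
\]
is a maximal ideal, and $P \neq 0$ by Proposition~\ref{prop:R}(2). We keep the notation $V$ and $U \subseteq M$ of Lemma~\ref{lem:rows}.

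\begin{lemma}
\label{lem:restrict}
The $R$-submodules of $V$ and of $M$ are the same as their $T$-submodules. The right $R$-module $V$ and the left $R$-module $M/U$ are simple and faithful.
\end{lemma}
\begin{proof}
Let $v \in V$ be supported in positions less than $n$, and let $t \in T$. Then $vt$ depends only on $\eps_n t$ modulo $s$, and $\eps_n t$ is finitely supported. By Proposition~\ref{prop:R}(2) there is $y \in R$ with $\eps_n y \equiv \eps_n t \pmod{sT}$, and so $vy = vt$. Thus $vR = vT$. The same argument, using $t \eps_n$, applies to $M$. Simplicity now follows from Lemma~\ref{lem:rows}.

An element $r \in R$ annihilates $V$ if and only if $r_{ij} \in s\mc{O}$ for all $i, j \geq 1$, and this is also the condition for $r$ to annihilate $M/U$. For such an $r$ and all $j \geq 1$ we have $e_{jj} T r \subseteq sT$. If $r$ were nonzero, Lemma~\ref{lem:cyclic}(3) would give $e_{jj} \in e_{jj} T r \subseteq sT$ for large $j$. So $r = 0$.
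\end{proof}

In a right module, the faithful composition factors can always be placed at the bottom.

\begin{lemma}
\label{lem:order}
Let $I$ be a nonzero right ideal of $R$. Then $R/I$ has a submodule $L$ of finite length, with all composition factors isomorphic to $V$, such that $(R/I)/L$ is annihilated by a power of $P$.
\end{lemma}
\begin{proof}
Having such a submodule is a property inherited by submodules and by homomorphic images. Choose $0 \neq c \in I$. By Proposition~\ref{prop:noeth} and Lemma~\ref{lem:cyclic}(1), $R/I$ is a subquotient of $W = \eps_n T/s^N \eps_n T$ for some $n$ and $N$. So it suffices to treat the $R$-module $W$.

Let $L = \{ w \in W \mid we_{00} = 0 \}$. This is a submodule, since $Te_{00} = e_{00}Te_{00}$. By Lemma~\ref{lem:rows}(2) it has a finite filtration with factors $V$, and these are simple over $R$ by Lemma~\ref{lem:restrict}. The quotient $W/L$ is $\mc{O}/s^N\mc{O}$, on which $r \in R$ acts as right multiplication by $r_{00}$. It is annihilated by $P^N$.
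\end{proof}

\begin{theorem}
\label{thm:SLC}
The prime ideals of $R$ are $0$ and $P$. The ring $R$ satisfies the right strong second layer condition, but not the left second layer condition.
\end{theorem}
\begin{proof}
Let $P'$ be a nonzero prime, and apply Lemma~\ref{lem:order} to $R/P'$. Since $V$ is faithful, it is not a subquotient of $R/P'$, and so $L = 0$. Thus $P'$ contains a power of $P$, and $P' = P$.

Consequently an undesirable right module would have to be a finitely generated faithful module $E$ in which $\ann_E(P)$ is essential. We show that there is no such module. Let $m \in E$. If $m$ had zero annihilator, then $mR \cong R$ would contain a nonzero element killed by $P$, which is impossible in a domain. So Lemma~\ref{lem:order} applies to $mR$. The submodule $L$ which it provides must be zero, since otherwise $E$ would contain a copy of the faithful simple module $V$, and this would meet $\ann_E(P)$ trivially. Hence $mR$ is annihilated by a power of $P$. As $E$ is finitely generated, it too is annihilated by a power of $P$, and so it is not faithful. This proves the right strong second layer condition.

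On the left, consider the module $M$. By Lemmas~\ref{lem:rows}(3) and \ref{lem:restrict}, its only $R$-submodules are $0$, $U$ and $M$. In particular $M$ is cyclic and uniform. The submodule $U \cong D \cong R/P$ is torsionfree over $R/P$. The quotient $M/U$ is simple and faithful, so $PM \neq 0$ and $U = \ann_M(P)$. Thus $M$ is an undesirable left module for $P$, with $P' = 0$, and the left second layer condition fails.
\end{proof}

\end{document}
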